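\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HF}{\mathbf H}
\newcommand{\PF}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Qa}{\overline{\mathbf Q}{}}
\newcommand{\Bb}{\mathbf B}
\newcommand{\Bn}{{\mathbf B^\circ}}
\newcommand{\hF}{\mathfrak h}
\newcommand{\MF}{\mathfrak M}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Oc}{\mathcal O}
\newcommand{\ve}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Magnetic Berezin--Li--Yau Inequality]{On the Berezin--Li--Yau
Inequality in the Plane with an Arbitrary Magnetic Field}
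\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Schr\"odinger operator with an arbitrary magnetic field is considered in a
planar set of finite area, with Dirichlet conditions. We prove that its
eigenvalues obey the Berezin--Li--Yau inequality with the quasi-classical
constant, and we find the best constants for the Riesz means of all orders. For
the Pauli operator with a periodic field of rational flux the opposite
inequality is obtained.
\end{abstract}


\maketitle

\section{Introduction}\label{intro}

This paper deals with estimates, uniform in the magnetic field, for the
eigenvalues $\lambda_1\le\lambda_2\le\dots$ of the operator $(-i\nabla-A)^2$
with Dirichlet conditions in an open set $\Omega\subset\R^2$ of finite area
$|\Omega|$. It uses the creation and annihilation operators of a variable
field, by means of which Rozenblum and Tashchiyan \cite{RT1}, \cite{RT2} studied
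the splitting of Landau levels.

In the absence of the field, the classical theorem of Berezin \cite{Be} and Li
and Yau \cite{LY} states that $\lambda_1+\dots+\lambda_n\ge2\pi n^2/|\Omega|$.
Equivalently, the inequality for the Riesz means
\begin{equation}\label{1:Riesz}
 \sum_j(\Lambda-\lambda_j)_+^\gamma\le
 \varrho\,\frac{|\Omega|\,\Lambda^{\gamma+1}}{4\pi(\gamma+1)},\qquad\Lambda>0,
\end{equation}
holds for all $\gamma\ge1$ with $\varrho=1$. This is the value prescribed by the
Weyl asymptotics.

The phase space volume does not feel the magnetic field, so one may ask whether
the same inequality holds for every $A$. The diamagnetic inequality gives no
answer, since it controls the heat trace but not the sums of eigenvalues.

For a \emph{constant} field the inequality was proved by Erd\H{o}s, Loss and
Vougalter \cite{ELV}; refinements for this case can be found in \cite{KW},
\cite{FLP}. Frank, Loss and Weidl \cite{FLW} showed that for $0\le\gamma<1$ the
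best factor for constant fields is $\varrho=2(\gamma/(\gamma+1))^\gamma$. In
particular, the magnetic version of P\'olya's conjecture is false. These results
rest on the explicit knowledge of the spectral function of the Landau
Hamiltonian.

For a \emph{general} field, Laptev and Weidl \cite{LW} obtained \eqref{1:Riesz}
with $\varrho=1$ for $\gamma\ge3/2$. For smaller $\gamma$ their theorem yields
$\varrho=(5/3)^{3/2}(\gamma/(\gamma+1))^\gamma$, see \cite{FLW}, \cite{Fr}. This
is about $1.076$ for $\gamma=1$ and $2.152$ for $\gamma=0$. As far as we know,
these have remained the best values, and the question about the range
$1\le\gamma<3/2$, discussed in \cite{ELV}, \cite{FH}, \cite{FLW}, has remained
open. The usual proof cannot be carried over. It needs a pointwise comparison of
the magnetic spectral function with the free one, and Frank and Hansson
\cite{FH} found that this comparison fails already for one Aharonov--Bohm
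solenoid.

We prove \eqref{1:Riesz} with $\varrho=1$ for all $\gamma\ge1$ and all
$A\in L_{2,\mathrm{loc}}(\Omega)$, matrix-valued potentials included. For
$\gamma<1$ it follows that the factor of \cite{FLW} serves for all fields. Thus
the best constant is found for every $\gamma\ge0$ (Theorems~\ref{6:Main} and
\ref{6:Sharp}). The same argument shows that an ideal Fermi gas in a periodic
field of rational flux is diamagnetic if it is spinless, and paramagnetic if it
is governed by the Pauli operator (Theorem~\ref{6:Periodic}). The method is
two-dimensional, and we make no claim about higher dimensions.

Our argument is related to the construction in \cite{RT1}, \cite{RT2}, which extends
the one of Iwatsuka \cite{Iw}. There the components $\PF_+$ and $\PF_-$ of the
Pauli operator are compared in two ways. The creation and annihilation operators
intertwine their resolvents exactly, whatever the field is. Besides, for a field
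tending to a constant, their spectral subspaces nearly coincide. We also use the
first relation, and instead of the second one we record how much these subspaces
overlap. It turns out that if each overlap is spread uniformly between the two
corresponding energies, the result obeys the Weyl law \emph{exactly}. A
non-commutative Hermite--Hadamard inequality then leads from $\PF_\pm$ to their
half-sum, the Schr\"odinger operator.

Some other ingredients have predecessors as well. Averaging over the momentum
comes from \cite{Be}, \cite{LY}. The trace of the identity in
Lemma~\ref{4:Deriv} is the well-known formula for the density of the regularized
Brown measure, see, e.g., \cite{HaSch}. The use of sum rules for estimating
Riesz means goes back to Harrell and Stubbe \cite{HaSt}.

\section{Schr\"odinger and Pauli operators}\label{setting}

\subsection{The constant field}
Points of the plane are written as $x=(x_1,x_2)$. A momentum
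$\xi=(\xi_1,\xi_2)$ is identified with the complex number $\zeta=\xi_1+i\xi_2$.
We write $d\xi$ for the Lebesgue measure and set
$\partial_\zeta=(\partial_{\xi_1}-i\partial_{\xi_2})/2$. As usual,
$t_+=\max(t,0)$, and $t_+^0$ is the indicator function of $(0,\infty)$.

With a magnetic potential $A=(A_1,A_2)$ we associate the operators
$\Pi_l=-i\partial_{x_l}-A_l$, $l=1,2$, and the \emph{annihilation and creation
operators}
\[
 \Q=\Pi_1+i\Pi_2,\qquad\Qa=\Pi_1-i\Pi_2 .
\]
For a smooth real $A$ with the field $\Bb=\partial_{x_1}A_2-\partial_{x_2}A_1$,
the Schr\"odinger operator $\HF=\Pi_1^2+\Pi_2^2$ and the components
$\PF_\pm=\HF\pm\Bb$ of the Pauli operator satisfy
\begin{equation}\label{2:Factor}
 \PF_+=\Q\Qa,\qquad\PF_-=\Qa\Q,\qquad\HF=\tfrac12(\PF_++\PF_-).
\end{equation}

Let the field be a constant $\Bn>0$. The Landau subspace
$\Lc_q=\Qa^q\ker\Q$, $q=0,1,\dots$, carries $\Bn/2\pi$ states per unit area. On
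this subspace $\PF_-$, $\HF$ and $\PF_+$ equal $2q\Bn$, $(2q+1)\Bn$ and
$(2q+2)\Bn$ respectively. Spread the weight $\Bn/2\pi$ uniformly over the
interval $[2q\Bn,(2q+2)\Bn]$. These intervals tile the half-line, and we obtain
the free density of states $1/4\pi$. The eigenvalues of $\HF$ lie at the
midpoints, so for a convex function $\varphi\ge0$
\[
 \frac{\Bn}{2\pi}\sum_{q\ge0}\varphi((2q+1)\Bn)\le
 \frac1{4\pi}\int_0^\infty\varphi(\lambda)\,d\lambda .
\]
We are going to show that both steps, the tiling and the midpoint inequality,
survive when no Landau levels are left.

\subsection{The general field}
Let $\Omega\subset\R^2$ be a nonempty open set of finite area and let $r\ge1$.
We suppose that $A_1,A_2$ take values in Hermitian $r\times r$ matrices and that
\begin{equation}\label{2:Cond}
 A_1,A_2\in L_{2,\mathrm{loc}}(\Omega).
\end{equation}
An ordinary magnetic field corresponds to $r=1$. Aharonov--Bohm solenoids are
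covered by removing their positions from $\Omega$. The operators $\Pi_l$ are
symmetric on $C_0^\infty(\Omega;\C^r)$. Therefore the quadratic form
\[
 \hF[u]=\|\Pi_1u\|^2+\|\Pi_2u\|^2=\tfrac12\bigl(\|\Q u\|^2+\|\Qa u\|^2\bigr),
 \quad u\in C_0^\infty(\Omega;\C^r),
\]
is closable in $L_2(\Omega;\C^r)$. Its closure defines the Dirichlet operator
$\HF_\Omega$.

We also need a finite-dimensional counterpart of \eqref{2:Factor}. For an
operator $Q$ in a finite-dimensional Hilbert space and $\zeta\in\C$ we set
\begin{equation}\label{2:Finite}
\begin{gathered}
 Q_\zeta=Q-\zeta,\qquad P_+(\zeta)=Q_\zeta Q_\zeta^*,\qquad
 P_-(\zeta)=Q_\zeta^*Q_\zeta,\\
 H(\zeta)=\tfrac12\bigl(P_+(\zeta)+P_-(\zeta)\bigr).
\end{gathered}
\end{equation}
If $Q=X_1+iX_2$ with self-adjoint $X_1,X_2$, then
$H(\zeta)=(X_1-\xi_1)^2+(X_2-\xi_2)^2$.

\subsection{The mixed trace}
Let $S,T$ be self-adjoint operators in the same space, having orthonormal bases
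of eigenvectors, $Se_j=\sigma_je_j$ and $Tf_k=\tau_kf_k$. For a Borel function
$\varphi\ge0$ we define the \emph{mixed trace}
\begin{equation}\label{2:Mixed}
 \MF(\varphi;S,T)=\sum_{j,k}|(e_j,f_k)|^2
 \int_0^1\varphi\bigl(\theta\sigma_j+(1-\theta)\tau_k\bigr)\,d\theta .
\end{equation}
It does not depend on the choice of the bases. Indeed, the sum of
$|(e_j,f_k)|^2$ over a pair of eigenspaces is the trace of the product of the
two spectral projections. For $\sigma,\tau\ge0$ and $s>0$ we have
\[
 \int_0^1\frac{d\theta}{(\theta\sigma+(1-\theta)\tau+s)^2}
 =\frac1{(\sigma+s)(\tau+s)} .
\]
So, if $S,T\ge0$ have Hilbert--Schmidt resolvents, then
\begin{equation}\label{2:MixedRes}
 \MF\bigl((\,\cdot+s)^{-2};S,T\bigr)=\Tr\bigl((S+s)^{-1}(T+s)^{-1}\bigr).
\end{equation}

\section{Approximating subspaces}\label{Subspaces}

In this section the problem is reduced to the operators \eqref{2:Finite}.
Multiplication by $e^{i\xi\cdot x}$ turns $\Q$ into $\Q-\zeta$. We look for a
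subspace that almost contains the products of given trial functions with all
$e^{i\xi\cdot x}$, $|\xi|\le K$, and whose dimension is close to the phase space
volume. This is the only place where the set $\Omega$ enters.

\begin{proposition}\label{3:Subsp}
Let $u_1,\dots,u_n\in C_0^\infty(\Omega;\C^r)$ and $\ve>0$. There exist
finite-dimensional subspaces $\Gc_K\subset C_0^\infty(\Omega;\C^r)$, $K\ge1$,
with the following properties.
\begin{enumerate}
\item Their dimensions satisfy
\begin{equation}\label{3:Dim}
 \limsup_{K\to\infty}K^{-2}\dim\Gc_K\le(1+\ve)^3\,\frac{r|\Omega|}{4\pi}.
\end{equation}
\item For $|\xi|\le K$ there are $w_j=w_j(K,\xi)\in\Gc_K$, $j=1,\dots,n$, such
that
\begin{equation}\label{3:Approx}
 \|w_j-e^{i\xi\cdot x}u_j\|+
 \sum_{l=1,2}\|(\Pi_l-\xi_l)w_j-e^{i\xi\cdot x}\Pi_lu_j\|\le CK^{-1},
\end{equation}
with $C$ independent of $K$ and $\xi$.
\end{enumerate}
\end{proposition}

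\begin{proof}
Let $F\subset\Omega$ be the union of the supports of the $u_j$. Take the closed
squares of a grid that meet $F$, and dilate each of them about its center by the
factor $\sqrt{1+\ve}$. Denote the interiors of the dilated squares by $D_\alpha$
and their common side by $a$. The sets $D_\alpha$ cover $F$. If the grid is fine
enough, their closures lie in $\Omega$, and then
\begin{equation}\label{3:Area}
 \sum_\alpha|D_\alpha|\le(1+\ve)|\Omega|.
\end{equation}
Choose $\chi_\alpha,\eta_\alpha\in C_0^\infty(D_\alpha)$ so that
$\sum_\alpha\chi_\alpha=1$ on $F$ and $\eta_\alpha=1$ on $\supp\chi_\alpha$. We
define $\Gc_K$ as the linear span of all functions
\[
 \eta_\alpha(x)e^{ik\cdot x}v,\qquad
 k\in\tfrac{2\pi}a\Z^2,\quad|k|\le(1+\ve)K,\quad v\in\C^r .
\]
The number of admissible $k$ is asymptotic to $(1+\ve)^2K^2a^2/4\pi$. Together
with \eqref{3:Area}, this gives \eqref{3:Dim}.

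Next, put $g_{\alpha j}(k)=\int e^{-ik\cdot x}\chi_\alpha u_j\,dx$; these are
Schwartz functions. We expand $e^{i\xi\cdot x}\chi_\alpha u_j$ in the Fourier
series on $D_\alpha$, multiply by $\eta_\alpha$ and sum over $\alpha$:
\[
 e^{i\xi\cdot x}u_j(x)=a^{-2}\sum_\alpha\sum_{k\in\frac{2\pi}a\Z^2}
 \eta_\alpha(x)e^{ik\cdot x}g_{\alpha j}(k-\xi).
\]
Let $w_j\in\Gc_K$ be the part of this sum with $|k|\le(1+\ve)K$. In the omitted
terms $|k-\xi|\ge|k|-K\ge\ve|k|/(1+\ve)$, and hence
$|g_{\alpha j}(k-\xi)|\le C|k|^{-5}$. So the difference
$d_j=w_j-e^{i\xi\cdot x}u_j$ and its gradient are $O(K^{-2})$, uniformly in $x$
and $\xi$. The support of $d_j$ lies in a fixed compact subset of $\Omega$, on
which $A$ is square integrable by \eqref{2:Cond}. Since $|\xi|\le K$, we get
$\|(\Pi_l-\xi_l)d_j\|=O(K^{-1})$. Finally,
$(\Pi_l-\xi_l)e^{i\xi\cdot x}u_j=e^{i\xi\cdot x}\Pi_lu_j$, and \eqref{3:Approx}
follows.
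\end{proof}

Let $G_K$ be the orthogonal projection onto $\Gc_K$. The operators
$X_l=G_K\Pi_l|_{\Gc_K}$ are self-adjoint in $\Gc_K$. Thus
$Q=X_1+iX_2$ and $Q^*$ are the compressions of the annihilation and creation
operators to $\Gc_K$. We denote by $H_K(\zeta)$ the operator $H(\zeta)$ in
\eqref{2:Finite} built from this $Q$.

\begin{proposition}\label{3:Lower}
Let the functions $u_1,\dots,u_n$ be orthonormal and let $\Lambda>0$. Then,
uniformly in $|\zeta|\le K$,
\begin{equation}\label{3:LowerEq}
 \Tr(\Lambda-H_K(\zeta))_+\ge\sum_{j=1}^n(\Lambda-\hF[u_j])-o(1),
 \qquad K\to\infty .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{3:Approx},
\[
 (H_K(\zeta)w_j,w_j)=\sum_{l}\|G_K(\Pi_l-\xi_l)w_j\|^2\le\hF[u_j]+O(K^{-1}),
\]
and the Gram matrix of $w_1,\dots,w_n$ differs from the unit matrix by
$O(K^{-1})$. The operator $\sum_j(\cdot,w_j)w_j$ has the same norm as the Gram
matrix. Therefore, for a suitable constant $C$, the operator
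$Y=(1+C/K)^{-1}\sum_j(\cdot,w_j)w_j$ satisfies $0\le Y\le1$. Consequently,
\begin{align*}
 \Tr(\Lambda-H_K(\zeta))_+&\ge\Tr\bigl(Y(\Lambda-H_K(\zeta))\bigr)\\
 &=(1+C/K)^{-1}\sum_j\bigl(\Lambda\|w_j\|^2-(H_K(\zeta)w_j,w_j)\bigr),
\end{align*}
which gives \eqref{3:LowerEq}.
\end{proof}

\section{Overlaps of spectral subspaces}\label{Overlaps}

Now let $Q$ be an arbitrary operator in a space of dimension $N<\infty$. We show
that the integral of the mixed trace of $P_+(\zeta)$ and $P_-(\zeta)$ does not
depend on $Q$. This replaces the tiling of the half-line by the intervals
between Landau levels.

For $s>0$ set $R_\pm=R_\pm(s,\zeta)=(P_\pm(\zeta)+s)^{-1}$. Since
$Q_\zeta P_-(\zeta)=P_+(\zeta)Q_\zeta$, we have $Q_\zeta R_-=R_+Q_\zeta$, and
hence
\begin{equation}\label{4:Intertw}
 Q_\zeta R_-Q_\zeta^*=P_+(\zeta)R_+=1-sR_+ .
\end{equation}
It is this relation that produces the approximate spectral projections in
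\cite[Sect.~4]{RT2}. Here it shows that the product of the two resolvents is a
derivative.

\begin{lemma}\label{4:Deriv}
For all $s>0$,
\begin{equation}\label{4:DerivEq}
 \partial_\zeta(Q_\zeta R_-)=-sR_+R_- ,
\end{equation}
and
\begin{equation}\label{4:Integral}
 \int_{\R^2}\Tr(R_+R_-)\,d\xi=\frac{\pi N}s .
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_\zeta Q_\zeta=-1$ and $\partial_\zeta Q_\zeta^*=0$. Therefore
$\partial_\zeta P_-(\zeta)=-Q_\zeta^*$ and $\partial_\zeta R_-=R_-Q_\zeta^*R_-$.
By \eqref{4:Intertw},
\[
 \partial_\zeta(Q_\zeta R_-)=-R_-+Q_\zeta R_-Q_\zeta^*R_-=-sR_+R_- .
\]
Integrate this identity over the disk $|\zeta|<\rho$. Green's formula gives
\[
 s\int_{|\zeta|<\rho}R_+R_-\,d\xi=
 -\frac12\int_0^{2\pi}\bar\zeta\,Q_\zeta R_-\Big|_{\zeta=\rho e^{it}}\,dt .
\]
As $|\zeta|\to\infty$, we have $Q_\zeta=-\zeta(1+O(|\zeta|^{-1}))$ and
$R_\pm=|\zeta|^{-2}(1+O(|\zeta|^{-1}))$. So the integral on the left converges
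absolutely as $\rho\to\infty$, and the right-hand side tends to $\pi$ times the
identity operator. It remains to take the trace.
\end{proof}

\begin{proposition}\label{4:Weyl}
For any Borel function $\varphi\ge0$ on $[0,\infty)$,
\begin{equation}\label{4:WeylEq}
 \int_{\R^2}\MF\bigl(\varphi;P_+(\zeta),P_-(\zeta)\bigr)\,d\xi
 =\pi N\int_0^\infty\varphi(\lambda)\,d\lambda .
\end{equation}
\end{proposition}

\begin{proof}
The eigenvalues and the spectral projections of $P_\pm(\zeta)$ are Borel
functions of $\zeta$, and all weights in \eqref{2:Mixed} are nonnegative. Hence
the left-hand side of \eqref{4:WeylEq} equals $\int\varphi\,d\nu$ for a
nonnegative Borel measure $\nu$ on $[0,\infty)$. By \eqref{2:MixedRes} and
\eqref{4:Integral}, for all $s>0$,
\[
 \int_0^\infty e^{-st}\,t\Bigl(\int e^{-t\lambda}\,d\nu(\lambda)\Bigr)dt
 =\int\frac{d\nu(\lambda)}{(\lambda+s)^2}=\frac{\pi N}s .
\]
The uniqueness theorem for the Laplace transform gives
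$\int e^{-t\lambda}d\nu(\lambda)=\pi N/t$. Applied once more, it gives
$d\nu=\pi N\,d\lambda$.
\end{proof}

\section{Trace inequalities}\label{Trace}

We turn to the midpoint inequality. For commuting operators it is the
Hermite--Hadamard inequality for the convex function $t_+$. The next statement
shows that commutativity is not needed.

\begin{proposition}\label{5:HH}
Let $S,T$ be self-adjoint operators in a finite-dimensional space, and let
$\psi(t)=t_+$. Then
\begin{equation}\label{5:HHEq}
 \Tr(S+T)_+\le2\,\MF(\psi;S,T)\le\Tr S_++\Tr T_+ .
\end{equation}
\end{proposition}

\begin{proof}
We use the notation of \eqref{2:Mixed} and set
$\kappa(\sigma,\tau)=2\int_0^1(\theta\sigma+(1-\theta)\tau)_+\,d\theta$. By
convexity, $\kappa(\sigma,\tau)\le\sigma_++\tau_+$. The sums of $|(e_j,f_k)|^2$
over $j$ and over $k$ equal $1$, and this proves the second inequality.

To prove the first one, let $E$ be the spectral projection of $S+T$
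corresponding to $(0,\infty)$. We split each overlap into two parts:
\[
 (e_j,f_k)=p_{jk}+q_{jk},\qquad
 p_{jk}=(Ee_j,f_k),\quad q_{jk}=((1-E)e_j,f_k).
\]
The ranges of $E$ and $1-E$ are orthogonal, so Parseval's identity gives
\[
 \sum_k|p_{jk}|^2=(Ee_j,e_j),\qquad\sum_j|p_{jk}|^2=(Ef_k,f_k),
\]
\[
 \sum_kp_{jk}\overline{q_{jk}}=0,\qquad\sum_jp_{jk}\overline{q_{jk}}=0 .
\]
By the first two relations,
$\Tr(S+T)_+=\Tr(ES)+\Tr(ET)=\sum_{j,k}(\sigma_j+\tau_k)|p_{jk}|^2$. By the last
two, we can add cross terms without changing the sum:
\begin{equation}\label{5:Cross}
 \Tr(S+T)_+=\sum_{j,k}\Bigl((\sigma_j+\tau_k)|p_{jk}|^2
 +2\bigl((\sigma_j)_++(\tau_k)_+\bigr)\re(p_{jk}\overline{q_{jk}})\Bigr).
\end{equation}
It is therefore sufficient to check that
\[
 \Delta=\kappa(\sigma,\tau)|p+q|^2-(\sigma+\tau)|p|^2
 -2(\sigma_++\tau_+)\re(p\bar q)\ge0
\]
for all $\sigma,\tau\in\R$ and $p,q\in\C$.

If $\sigma,\tau\ge0$, then $\kappa=\sigma+\tau$ and
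$\Delta=(\sigma+\tau)|q|^2$. If $\sigma,\tau\le0$, then $\kappa=0$ and
$\Delta=|\sigma+\tau|\,|p|^2$. If $\sigma>0>\tau$, then
$\kappa=\sigma^2/(\sigma-\tau)$ and
\begin{align*}
 (\sigma-\tau)\Delta&=\sigma^2|p+q|^2-(\sigma^2-\tau^2)|p|^2
 -2\sigma(\sigma-\tau)\re(p\bar q)\\
 &=\tau^2|p|^2+2\sigma\tau\re(p\bar q)+\sigma^2|q|^2=|\tau p+\sigma q|^2 .
\end{align*}
The case $\tau>0>\sigma$ follows, since $\Delta$ is symmetric in $\sigma,\tau$.
\end{proof}

Combining this with Section~\ref{Overlaps}, we obtain the finite-dimensional
form of the main result.

\begin{theorem}\label{5:Matrix}
For any Hermitian $N\times N$ matrices $X_1,X_2$ and any $\Lambda>0$,
\begin{equation}\label{5:MatrixEq}
 \int_{\R^2}\Tr\bigl(\Lambda-(X_1-\xi_1)^2-(X_2-\xi_2)^2\bigr)_+\,d\xi
 \le\frac{\pi N\Lambda^2}2 .
\end{equation}
\end{theorem}

\begin{proof}
Let $Q=X_1+iX_2$ and $\varphi(\lambda)=(\Lambda-\lambda)_+$. We apply
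Proposition~\ref{5:HH} to $S=\Lambda-P_+(\zeta)$ and $T=\Lambda-P_-(\zeta)$.
Since $S+T=2(\Lambda-H(\zeta))$, we get
\begin{equation}\label{5:Pointwise}
\begin{split}
 \Tr\varphi(H(\zeta))&\le\MF\bigl(\varphi;P_+(\zeta),P_-(\zeta)\bigr)\\
 &\le\tfrac12\Tr\varphi(P_+(\zeta))+\tfrac12\Tr\varphi(P_-(\zeta)).
\end{split}
\end{equation}
Now integrate the first inequality and use \eqref{4:WeylEq}.
\end{proof}

For commuting $X_1,X_2$ both sides of \eqref{5:MatrixEq} are equal. So the
commutator, which plays the part of the magnetic field, can only decrease the
integral.

\section{Eigenvalue estimates}\label{Eigenvalues}

We return to the operator $\HF_\Omega$ and prove the main theorem.

\begin{theorem}\label{6:Main}
Let $\Omega\subset\R^2$ be a nonempty open set of finite area, and let $A_1,A_2$
be Hermitian $r\times r$ matrix functions in $L_{2,\mathrm{loc}}(\Omega)$. Then
the spectrum of $\HF_\Omega$ is discrete, and its eigenvalues
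$\lambda_1\le\lambda_2\le\dots$, counted with multiplicity, satisfy
\begin{gather}
 \sum_j(\Lambda-\lambda_j)_+\le\frac{r|\Omega|}{8\pi}\Lambda^2,
 \qquad\Lambda>0,\label{6:Berezin}\\
 \sum_{j=1}^n\lambda_j\ge\frac{2\pi n^2}{r|\Omega|},
 \qquad n=1,2,\dots.\label{6:LiYau}
\end{gather}
\end{theorem}

\begin{proof}
Let $u_1,\dots,u_n\in C_0^\infty(\Omega;\C^r)$ be orthonormal. Fix $\ve>0$ and
take the subspaces $\Gc_K$ of Proposition~\ref{3:Subsp}. We integrate
\eqref{3:LowerEq} over the disk $|\zeta|\le K$ and apply
Theorem~\ref{5:Matrix} in $\Gc_K$:
\[
 \pi K^2\Bigl(\sum_{j=1}^n(\Lambda-\hF[u_j])-o(1)\Bigr)
 \le\int_{\R^2}\Tr(\Lambda-H_K(\zeta))_+\,d\xi
 \le\frac{\pi\Lambda^2}2\dim\Gc_K .
\]
Divide by $\pi K^2$, let $K\to\infty$ using \eqref{3:Dim}, and then let
$\ve\to0$. This gives
\begin{equation}\label{6:Trial}
 \sum_{j=1}^n(\Lambda-\hF[u_j])\le\frac{r|\Omega|}{8\pi}\Lambda^2 .
\end{equation}
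By approximation and the Gram--Schmidt process, \eqref{6:Trial} extends to all
orthonormal systems in the form domain of $\HF_\Omega$.

If the $u_j$ lie in the spectral subspace corresponding to $[0,\Lambda/2]$, the
left-hand side of \eqref{6:Trial} is at least $n\Lambda/2$. So this subspace is
finite-dimensional for every $\Lambda$, and the spectrum is discrete. Taking as
$u_j$ the eigenfunctions with $\lambda_j<\Lambda$, we obtain \eqref{6:Berezin}.
Taking the first $n$ eigenfunctions and $\Lambda=4\pi n/(r|\Omega|)$, we obtain
\eqref{6:LiYau}.
\end{proof}

The Riesz means of other orders are treated by known arguments, from \cite{AL}
for $\gamma>1$ and from \cite{FLW} for $\gamma<1$. We set
\[
 \varrho_0=2,\qquad
 \varrho_\gamma=2\Bigl(\frac\gamma{\gamma+1}\Bigr)^\gamma\ \ (0<\gamma<1),
 \qquad\varrho_\gamma=1\ \ (\gamma\ge1).
\]

\begin{theorem}\label{6:Sharp}
Under the conditions of Theorem~\ref{6:Main}, for all $\gamma\ge0$ and
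$\Lambda>0$,
\begin{equation}\label{6:SharpEq}
 \sum_j(\Lambda-\lambda_j)_+^\gamma\le
 \varrho_\gamma\,\frac{r|\Omega|\,\Lambda^{\gamma+1}}{4\pi(\gamma+1)} .
\end{equation}
In particular, $\lambda_n\ge2\pi n/(r|\Omega|)$. For no $\gamma\ge0$ can
$\varrho_\gamma$ be replaced by a smaller constant independent of $\Omega$, $A$
and $\Lambda$.
\end{theorem}

\begin{proof}
For $\gamma>1$ and $\lambda\ge0$ we have
\[
 (\Lambda-\lambda)_+^\gamma=
 \gamma(\gamma-1)\int_0^\Lambda(\Lambda-t)^{\gamma-2}(t-\lambda)_+\,dt ,
\]
and \eqref{6:SharpEq} follows from \eqref{6:Berezin} by integration. For
$0\le\gamma<1$ put $\mu=2\Lambda/(\gamma+1)$. The supremum of
$t^\gamma/(t+\mu-\Lambda)$ over $t>0$ is attained at
$t=\gamma\Lambda/(\gamma+1)$ (as $t\to0$, if $\gamma=0$). This gives
\[
 (\Lambda-\lambda)_+^\gamma\le
 \tfrac12\varrho_\gamma(\gamma+1)\Lambda^{\gamma-1}(\mu-\lambda)_+ .
\]
Now \eqref{6:SharpEq} follows from \eqref{6:Berezin} with $\mu$ in place of
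$\Lambda$.

It suffices to check the sharpness for $r=1$, since one can pass to direct sums.
For $\gamma\ge1$ it follows from the Weyl asymptotics with $A=0$. For $\gamma<1$
we recall the example of \cite{FLW}. Let the field be a constant $\Bn$ and let
$\Bn<\Lambda<3\Bn$. When $\Omega$ runs through expanding squares, the left-hand
side of \eqref{6:SharpEq} divided by $|\Omega|$ tends to
$(2\pi)^{-1}\Bn(\Lambda-\Bn)^\gamma$. This coincides with the right-hand side
divided by $|\Omega|$ if $\Lambda=(\gamma+1)\Bn$. For $\gamma=0$ one lets
$\Lambda$ decrease to $\Bn$.
\end{proof}

So far we have not used the second inequality in \eqref{5:Pointwise}. It gives a
bound of the opposite sign for the Pauli operator. Let $r=1$ and let $\Bb$ be a
smooth field on the plane, periodic with respect to a lattice $\Gamma$. We
suppose that the flux through a cell $\Oc$ is a rational multiple of $2\pi$.
After passing to a sublattice we may assume that it lies in $2\pi\Z$.

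By the magnetic Bloch theory (see, e.g., \cite{Sj}), $\HF$ and $\PF_\pm$ are
direct integrals, over a cell $\Oc^*$ of the dual lattice $\Gamma^*$, of the
operators \eqref{2:Finite}. Here $|\Oc|\,|\Oc^*|=4\pi^2$, and $Q$ is now the
first order elliptic operator $\Q$ acting on sections of a Hermitian line bundle
over the torus $\R^2/\Gamma$. The trace per unit area is
\[
 \mathcal T(\varphi(\HF))=(2\pi)^{-2}\int_{\Oc^*}\Tr\varphi(H(\zeta))\,d\xi ,
\]
and similarly for $\PF_\pm$.

\begin{theorem}\label{6:Periodic}
Let $\Bb$ be a smooth periodic field with rational flux. Let $\varphi$ be a
continuous convex function on $[0,\infty)$ tending to zero at infinity. Then
\begin{equation}\label{6:PeriodicEq}
 \mathcal T(\varphi(\HF))\le\frac1{4\pi}\int_0^\infty\varphi(\lambda)\,d\lambda
 \le\tfrac12\mathcal T(\varphi(\PF_+))+\tfrac12\mathcal T(\varphi(\PF_-)).
\end{equation}
\end{theorem}

\begin{proof}
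Since $\varphi(\lambda)=\int_{(0,\infty)}(t-\lambda)_+\,d\varphi'(t)$ with a
nonnegative measure $d\varphi'$, we may assume that
$\varphi(\lambda)=(\Lambda-\lambda)_+$. The operators $H(\zeta)$ and
$P_\pm(\zeta)$ have discrete spectra and smooth eigenfunctions, and $R_\pm$ are
Hilbert--Schmidt operators.

The proof of Proposition~\ref{5:HH} applies to $S=\Lambda-P_+(\zeta)$ and
$T=\Lambda-P_-(\zeta)$. Indeed, $E$ has finite rank, its range lies in the
domains of $S$ and $T$, and only finitely many $\sigma_j,\tau_k$ are positive.
So the series \eqref{5:Cross} converges absolutely, and \eqref{5:Pointwise}
holds. Thus it is sufficient to prove \eqref{4:WeylEq} with $\Oc^*$ in place of
$\R^2$ and with $N=1$. By the proof of Proposition~\ref{4:Weyl}, this reduces to
\begin{equation}\label{6:Is}
 I(s):=s\int_{\Oc^*}\Tr(R_+R_-)\,d\xi=\pi,\qquad s>0 .
\end{equation}

The identity \eqref{4:DerivEq} remains valid, with the same proof. For $s,s'>0$
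consider the operator
\[
 W(\zeta)=Q_\zeta\bigl(R_-(s,\zeta)-R_-(s',\zeta)\bigr)
 =(s'-s)Q_\zeta R_-(s,\zeta)R_-(s',\zeta).
\]
By ellipticity it is a smooth function of $\zeta$ with values in the bounded
operators from $L_2$ to the Sobolev space of order $3$. On a two-dimensional
torus the embedding of this space into $L_2$ is of trace class, so $W$ is smooth
in the trace norm. The function $\Tr W(\zeta)$ is $\Gamma^*$-periodic, since a
shift of $\xi$ by $k\in\Gamma^*$ amounts to the conjugation by $e^{ik\cdot x}$.
Hence, by \eqref{4:DerivEq},
\[
 I(s')-I(s)=\int_{\Oc^*}\partial_\zeta\Tr W(\zeta)\,d\xi=0 .
\]

To find the constant value of $I$, let $s\to\infty$. From
$R_+-R_-=-2R_+\Bb R_-$ we get
\[
 |\Tr(R_+R_-)-\Tr R_-^2|\le2s^{-1}\max|\Bb|\,\Tr R_-^2 .
\]
The Weyl asymptotics for $P_-(\zeta)$ is uniform in $\zeta\in\Oc^*$ and gives
$s\Tr R_-^2\to|\Oc|/4\pi$. Therefore $I(s)=|\Oc|\,|\Oc^*|/4\pi=\pi$, and
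\eqref{6:Is} is proved.
\end{proof}

For a constant field $\Bn$ and $\varphi(\lambda)=(2q\Bn-\lambda)_+$,
$q=1,2,\dots$, both inequalities in \eqref{6:PeriodicEq} become equalities. For
$\varphi(\lambda)=\beta^{-1}\log(1+e^{\beta(\mu-\lambda)})$ the theorem says
that the field does not increase the pressure of the spinless Fermi gas and does
not decrease that of the Pauli gas, at any inverse temperature $\beta$ and any
chemical potential $\mu$. For $\varphi(\lambda)=e^{-t\lambda}$ the second
inequality is a paramagnetic inequality of the kind conjectured by Hogreve,
Schrader and Seiler \cite{HSS}; a version for determinants is due to Brydges,
Fr\"ohlich and Seiler \cite{BFS}. Our statement concerns the purely magnetic
case. In the presence of an electric potential the conjecture is false, as was
shown by Avron and Simon \cite{AS}.

\end{document}
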